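\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\Ver}{\mathrm{Vert}}
\renewcommand{\qedsymbol}{Q.E.D.}

\title[Rulings of Uniruled Divisors]{Rulings of Uniruled Divisors on Irreducible Symplectic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with finitely many exceptions in each dimension, every positive curve class on a general polarized irreducible symplectic manifold with $b_2\geqslant 5$ is the class of an irreducible rational curve that rules a divisor. The curves are obtained by smoothing trees built from sections of a Lagrangian fibration over lines.
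\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a projective irreducible symplectic manifold of dimension $2n$ and $q$ its Beauville--Bogomolov form. For $\beta\in H_2(X,\Z)$, define $\beta^\sharp\in H^2(X,\Q)$ by $q(\alpha,\beta^\sharp)=\alpha\cdot\beta$, and put $q(\beta)=q(\beta^\sharp)$. A uniruled prime divisor $D\subset X$ is covered by a unique family of rational curves, its \emph{rulings}. We denote their class by
\[
\rho_D\in H_2(X,\Z).
\]
Rulings of negative square are the curves contracted by divisorial contractions. For instance, Nagai \cite{N} showed that the cone of curves of O'Grady's sixfold over the Donaldson--Uhlenbeck compactification is spanned by two of them. Such curves disappear on a general polarized deformation, where every curve class is proportional to the dual of the polarization. The basic question is then which of these positive classes are classes of rulings.

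For K3 surfaces the answer is that all of them are. This is due to Bogomolov and Mumford and to Mori--Mukai \cite{MM} for the primitive class, and to Chen \cite{Ch} for its multiples. In higher dimension there are exceptions, found by Oberdieck--Shen--Yin \cite[Corollary A.3]{OSY}. Charles--Mongardi--Pacienza \cite{CMP} proved that in $K3^{[n]}$ type, for fixed $n$, the primitive class rules a divisor outside finitely many polarized families. Mongardi--Pacienza \cite{MP} treated the generalized Kummer type. For O'Grady's examples, Bertini \cite{Be} found uniruled divisors in four polarized families of tenfolds, and Bertini--Grossi \cite{BG} treated the singular sixfolds. Each of these works starts from an explicit model of the deformation type.

In this article we answer the question up to finitely many exceptions in each dimension. The result covers all deformation types with $b_2\geqslant5$, known or not, and all classes, primitive or not.

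\begin{MainTheorem}
For every $n\geqslant2$ there is a constant $C(n)$ with the following property. Let $X$ be a projective irreducible symplectic manifold of dimension $2n$ with $b_2(X)\geqslant5$, and let $\beta\in H_2(X,\Z)$ be a class such that $\beta^\sharp$ is ample and $q(\beta)\geqslant C(n)$.
\begin{enumerate}[(i)]
\item A general deformation of the pair $(X,\beta)$ contains a uniruled prime divisor $D$ with $\rho_D=\beta$.
\item On $X$ itself, the stable maps of genus zero and class $\beta$ cover a divisor, and $\beta$ is the class of a connected effective sum of rulings.
\end{enumerate}
\end{MainTheorem}

The pairs with $q(\beta)<C(n)$ form finitely many deformation classes, and by \cite{OSY} some exceptions must be allowed. To our knowledge, the assertion for all large multiples of a class is new even in $K3^{[n]}$ type, and the assertion for primitive classes is new for both of O'Grady's types. Torsion in $H_2(X,\Z)$ is allowed. Every Hodge class in $H_2(X,\Z)$ is a difference of two classes to which (ii) applies. Hence rulings generate all such classes, and the theorem contains the integral Hodge conjecture for one-cycles, which Mongardi--Ottem \cite{MO} proved for Beauville's two series.

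As in \cite{MM}, we construct a rigid reducible curve on a special manifold and show that it becomes irreducible under deformation. Our special manifolds are Lagrangian fibrations over $\PP^n$, which exist by the recent theorems of Engel--Mauri \cite{EM} and OpenAI \cite{OA}. On elliptic K3 surfaces, curves made of a section and of fibers were used by Bryan--Leung \cite{BL}. Rigid chains with repeated components appear in \cite{BHT,LL}. Sections over the lines of $\PP^n$ were studied by Fu--Wang--Zheng \cite{FWZ} in order to bound $b_2$, and we indicate in \S\S3 and 4 where our arguments overlap with theirs. They look for sections that sweep out as little as possible. We need the opposite, namely sections that sweep out a divisor, and we need them in prescribed integral classes.

Section 1 fixes the notation and states the existence theorem for such sections (Theorem \ref{sections}). In \S2 we show that trees of rulings deform. The topology of the fibration over a line is studied in \S3, and Theorem \ref{sections} is proved in \S4. In \S5 we join sections into trees whose classes can be adjusted exactly. The Main Theorem follows in \S6.

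One may ask for the list of exceptional classes, but our constant $C(n)$ is not effective. The hypothesis $b_2\geqslant5$, satisfied by all known examples, is used for the existence of isotropic classes and of enough deformations of a fibration.

\section{Rulings and Lagrangian fibrations}

Throughout, $X$ has dimension $2n\geqslant4$ and $b_2\geqslant5$, and $\sigma$ is its symplectic form. We put $\Lambda=H^2(X,\Z)$ and let $\delta$ be the absolute value of its discriminant, so that $\delta\beta^\sharp\in\Lambda$ for all $\beta$. We say that $\sigma^{n-1}$ vanishes on a subvariety $Z$ if it vanishes on the smooth locus of $Z$. In that case its pull-back to any smooth variety mapping into $Z$ vanishes, as one sees by resolving $Z$.

\subsection{}\label{full}
Consider a family of non-constant stable maps of genus zero to $X$ over an irreducible variety $S$. We freely replace $S$ by smooth varieties that are generically finite over it. Thus we may assume that the components form $\PP^1$-bundles and that the nodes form sections. On each of these bundles $\sigma$ is the pull-back of a closed $2$-form $\sigma_S$ on $S$. This form is the same for all components, because adjacent ones share a section.

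On the subvariety swept out by a non-contracted component, $\sigma$ has the same generic rank as $\sigma_S$, and its kernel contains the direction of the curve. So this subvariety is not $X$, and it is a divisor if and only if $\sigma_S^{n-1}\neq0$. In that case we call the family \emph{full}. Every non-contracted component of a general member of a full family sweeps out a divisor $D$, and its image is the closure of a leaf of the kernel of $\sigma_{|D}$. These leaves are the rulings of $D$. They are parametrized by a variety $B_D$ of dimension $2n-2$ with a generically non-degenerate $2$-form, and $\sigma_S$ is the pull-back of this form by the dominant map $S\to B_D$.

\begin{lemma}[cf. \cite{CMP}, \S3]\label{dual}
The class $\rho_D^\sharp$ is a positive multiple of $[D]$.
\end{lemma}

\begin{proof}
For $\alpha\in H^{1,1}(X)$, integration along the rulings gives
\[
\int_D\alpha\,(\sigma\bar\sigma)^{n-1}=(\alpha\cdot\rho_D)\int_{B_D}(\sigma_{B_D}\bar\sigma_{B_D})^{n-1}.
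\]
The left hand side is $q(\alpha,D)$ times a positive constant.
\end{proof}

\subsection{}\label{known}
We use the following results.
\begin{enumerate}[(a)]
\item If $X$ is projective and $L\in\Lambda$ is nef, primitive and isotropic, there is a Lagrangian fibration $f:X\to\PP^n$ with $L=f^*\mathcal O(1)$. This combines semiampleness \cite[Theorem 1.2]{EM}, the determination of the base \cite{OA}, and the primitivity of $f^*\mathcal O(1)$ \cite[\S1.2]{KV}. In each dimension there are finitely many deformation types with $b_2\geqslant5$ \cite[Corollary 1.3]{EM}.
\item For such an $f$, all components of all fibers are Lagrangian, so $f$ is flat \cite{M1}. One has $R^if_*\mathcal O_X\cong\Omega^i_{\PP^n}$ \cite{M2}. The restriction of $H^2(X,\Q)$ to a smooth fiber has rank one, and $f$ deforms along with $L$ \cite{M3}. The critical values of $f$ form a divisor \cite[Proposition 3.1]{HO}.
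\item Let $\mathcal T$ be a connected component of the Teichm\"uller space and $\Gamma$ its stabilizer in the mapping class group. The period map of $\mathcal T$ is a surjective local isomorphism, and the image of $\Gamma$ in $O(\Lambda)$ has finite index \cite{V}. There is a set of primitive classes $z\in\Lambda$, the \emph{wall classes}, with the following properties \cite{AV1,AV2,AV3}. Their squares are negative and bounded. For a given period, the hyperplanes orthogonal to the wall classes of type $(1,1)$ cut the positive cone into chambers, and taking the K\"ahler cone is a bijection from the points of $\mathcal T$ with this period to the chambers. The class of a prime divisor of negative square is a multiple of a wall class.
\end{enumerate}
By (c), the locus $\mathcal T_h\subset\mathcal T$ where a given class $h$ with $q(h)>0$ is ample is the complement of countably many hypersurfaces in a connected period domain. In particular it is connected.

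\subsection{}\label{star}
Let $X$ be projective, $f:X\to\PP^n$ a Lagrangian fibration, and $L=f^*\mathcal O(1)$. We shall assume:
\begin{equation}\tag{$*$}
\text{no prime divisor $E\subset X$ satisfies $q(E,L)=0$ and $q(E)<0$.}
\end{equation}
Then the pull-back of every prime divisor of $\PP^n$ is reduced and irreducible. Indeed, a component $E$ of it has $q(E,L)=0$. By $(*)$ and the Hodge index theorem, $[E]$ is a multiple of $L$. It is an integral multiple since $L$ is primitive, so $E$ is a pull-back.

Let $\Delta=\sum\Delta_j$ be the reduced divisor of critical values and $U=\PP^n\setminus\Delta$. Put $F_j=f^*\Delta_j$. We shall see in Lemma \ref{singfiber} that $F_j$ is uniruled. We call its rulings \emph{vertical}, write $\rho_j$ for their class, and put
\[
\Ver=\sum_j\Z\rho_j\subset H_2(X,\Z).
\]
For $\nu\in\Ver$ we define $\deg\nu\in\Q$ by $\nu^\sharp=(\deg\nu)L$. The group $\Ver$ has finite index in $\{\nu\mid\nu^\sharp\in\Q L\}$. By a \emph{section} we always mean a section of $f$ over a line of $\PP^n$.

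\begin{theorem}\label{sections}
Assume $(*)$, and let $\gamma\in H_2(X,\Z)$ be a Hodge class with $L\cdot\gamma=1$. Then there are infinitely many prime divisors $D$, ruled by sections over general lines, such that $\rho_D\equiv\gamma$ modulo $\Ver$.
\end{theorem}

A more precise form is given by Proposition \ref{existprog} and Lemma \ref{prog}.

\section{Trees of rulings}

\begin{definition}
A \emph{tree} is a general member of a full family of stable maps of genus zero such that each component is the normalization of a ruling, and adjacent components are rulings of different divisors.
\end{definition}

Non-adjacent components may have the same image. Trees are built one component at a time by the next lemma.

\begin{lemma}\label{attach}
Let $x$ be a smooth point of a tree, lying on a ruling of $D$. Suppose that $x$ maps into a uniruled prime divisor $D'\neq D$. Then one obtains a tree by attaching a ruling of $D'$ at $x$.
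\end{lemma}

\begin{proof}
We may assume that $x$ is given by a section of the family over $S$. Choose a morphism $\mathcal C'\to B'$ of smooth projective varieties that is a model of the family of rulings of $D'$, with a surjective morphism $\mathcal C'\to D'$. After a generically finite base change, $x$ lifts to a map $S\to\mathcal C'$. Then $\sigma_S$ is pulled back from $B'$. As $\sigma_S^{n-1}\neq0$, the map $S\to B'$ is dominant. Thus $x$ lies on a general ruling of $D'$, which we attach. The new family is again full.
\end{proof}

\begin{lemma}\label{rigid}
The space $\overline M_0(X,\beta)$ has dimension $2n-2$ at any tree $\varphi$ of class $\beta$.
\end{lemma}

\begin{proof}
An irreducible component $\mathcal M$ through $\varphi$ contains the family of which $\varphi$ is a general member. So $\mathcal M$ is full. Each non-contracted component of its general member defines a map to some $B_D$. By \S\ref{full}, the differentials of all these maps have the same kernel, namely that of $\sigma_{\mathcal M}$. Hence the image of $\mathcal M$ in the Chow variety has dimension $2n-2$.

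It remains to see that $\varphi$ has no deformation with a constant image cycle. Such a deformation cannot smooth a node, because the two branches map to different irreducible curves. Hence each component remains the normalization of a fixed curve. Each node maps to the intersection of two distinct fixed curves, which is finite. So the deformation is constant.
\end{proof}

\begin{proposition}\label{smoothing}
Let $\varphi$ be a tree of class $\beta$ on a projective $X\in\mathcal T$, with $q(\beta)>0$. Assume that no node divides $\varphi$ into two parts whose classes are proportional to $\beta$ in $H_2(X,\Q)$. Then $\beta$ is the class of a ruling on a general member of $\mathcal T_{\beta^\sharp}$.
\end{proposition}

\begin{proof}
We use the dimension count of \cite[Proposition 3.1]{CMP}. Every component through $\varphi$ of the space of stable maps to the fibers of the Kuranishi family has dimension at least
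\[
\dim\Def(X)+2n-3=\dim\Def(X,\beta)+2n-2.
\]
It lies over the smooth hypersurface $\Def(X,\beta)$ on which $\beta$ remains a Hodge class. By Lemma \ref{rigid}, it is open over $\Def(X,\beta)$ near $\varphi$, with fibers of dimension $2n-2$. The evaluation map is quasi-finite at a general point of the curve $\varphi$, and it remains so nearby. Hence the nearby fibers contain full families.

Take a nearby $X_t$ of Picard number one. Then $\beta^\sharp$ is ample on $X_t$, and all curve classes are proportional to $\beta$. By the assumption, no node of $\varphi$ survives on $X_t$. We therefore get a full family of maps $\PP^1\to X_t$ along which the space of stable maps has dimension $2n-2$. Its general member covers a ruling. The degree is one, since covers of higher degree would give additional moduli. So $\beta$ is the class of a ruling on $X_t$.

This property is constructible in polarized families, and it holds at the very general points of an open subset of the connected space $\mathcal T_{\beta^\sharp}$. The assertion follows.
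\end{proof}

\section{The fibration over a general line}

In \S\S3--5 we keep the notation of \S\ref{star} and assume $(*)$. Let $\ell\subset\PP^n$ be a general line, so that $Y=f^{-1}(\ell)$ is smooth of dimension $n+1$. We write $X_t=f^{-1}(t)$. We denote by $\V$ the variation of Hodge structure on $U$ with fibers $H_1(X_b,\Q)$. It is self-dual by the polarization.

The following lemma can be read off from the classification of singular fibers \cite{HO}; see also \cite[Corollary 1.2]{KOS} and \cite[Lemma 2.2]{FWZ}. We give a proof, by the method of \cite{HO}, in the form we need.

\begin{lemma}\label{singfiber}
Let $t\in\ell\cap\Delta_j$.
\begin{enumerate}[(i)]
\item The divisor $F_j$ is uniruled, and the image of $\pi_2(X_t)$ in $H_2(X,\Z)$ is contained in $\Z\rho_j$.
\item The local monodromy $T_t$ of $\V$ satisfies $\rank(T_t-1)\leqslant2$ and does not have the eigenvalue $-1$.
\end{enumerate}
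\end{lemma}

\begin{proof}
Let $u_1,\dots,u_{n-1}$ be local equations of $\ell$ at $t$. As $Y$ is smooth, their Hamiltonian flows define a locally free action of $\C^{n-1}$ on $Y$ near $X_t$, which preserves $f$. So $f_{|Y}$ is locally a function $h(x,y)$ on $\C^{n-1}\times\C^2$. Since $F_j$ is reduced and $t$ is a general point of $\Delta_j$, the fiber $X_t$ is reduced and $h$ has at most an isolated critical point. In particular the normalization $\hat X_t$ is smooth.

The fiber $X_t$ is connected and singular, with trivial dualizing sheaf. So on each component of $\hat X_t$ the conductor is a non-zero effective anticanonical divisor, and the component is uniruled.

As $t$ is general, $\hat X_t$ is a smooth fiber of the normalization of $F_j$ over $\Delta_j$. Contract $\sigma$ with local lifts of the tangent vectors $\partial/\partial u_i$ of $\Delta_j$. Because the fiber is Lagrangian, this gives global holomorphic $1$-forms $\omega_1,\dots,\omega_{n-1}$ on $\hat X_t$, dual up to sign to the Hamiltonian fields. Their common kernel is a regular foliation of rank one. The group $\C^{n-1}$ acts transversally to it, and hence permutes the leaves in each component transitively. A rational curve is a leaf. Therefore all leaves are smooth rational curves with trivial normal bundle. The general ones are rulings of $F_j$, so all have class $\rho_j$.

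The $\omega_i$ have continuous local primitives on $X_t$. Indeed, the singular locus is locally an orbit, so primitives on the branches that agree at one point agree along it. On the universal cover of $X_t$ we thus get an equivariant map to $\C^{n-1}$. The cover is therefore homeomorphic to $\C^{n-1}\times\Theta$, where $\Theta$ is a locally finite union of images of leaves. Its second homology is generated by these leaves, which proves (i).

Since $X_t$ is compact, the periods of the $\omega_i$ span $\C^{n-1}$ over $\mathbb R$. So $b_1(X_t)\geqslant2n-2$. For $b$ near $t$, the group $H^1(X_t,\Q)$ injects into the $T_t$-invariants of $H^1(X_b,\Q)$, which gives the bound on the rank. The cokernel of $H^1(X_t,\Q)\to H^1(X_b,\Q)$ embeds in a sum of Milnor cohomology groups of the germs $h$. The conductor has degree $2$ on each leaf. So each germ is a node, a cusp, a tacnode or an ordinary triple point. The monodromy eigenvalues of these germs have order $1$, $3$, $4$ or $6$.
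\end{proof}

\begin{lemma}\label{lefschetz}
\begin{enumerate}[(i)]
\item $H_1(Y,\Z)=0$, and $H_2(Y,\Z)\to H_2(X,\Z)$ is surjective.
\item $\V_{|\ell\cap U}$ has no invariants, and $\deg\Delta\geqslant2n$.
\item $H^{2,0}(Y)=\C\,\sigma_{|Y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $b\in\ell$ be general and $\widetilde X$ the blowing-up of $X$ along $X_b$. Projection from $b$ gives a flat morphism $\pi:\widetilde X\to\PP^{n-1}$ having $Y$ as a fiber. The exceptional divisor is $X_b\times\PP^{n-1}$. Fix a section $\Sigma=\{x\}\times\PP^{n-1}$ of $\pi$. Let $P^\circ$ be the set of regular values of $\pi$ and $\widetilde X^\circ=\pi^{-1}(P^\circ)$. By \S\ref{star}, the pull-back by $\pi$ of each prime divisor is reduced and irreducible. We take cohomology with coefficients in $\Q/\Z$.

The fibers of $Y\to\ell$ are reduced, so $H_1(X_b,\Z)\to H_1(Y,\Z)$ is surjective. Hence $R^1\pi_*(\Q/\Z)$ is constant on $P^\circ$. Since $\pi$ has a section, each class in $H^1(Y)$ extends to a class on $\widetilde X^\circ$ that vanishes on $\Sigma\cap\widetilde X^\circ$. A meridian of each divisor in $\widetilde X\setminus\widetilde X^\circ$ can be taken in $\Sigma$. So the class extends to the simply connected manifold $\widetilde X$, and it is zero. Thus $H_1(Y,\Z)=0$.

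Now let $\alpha\in H^2(X)$ vanish on $Y$. By the Leray spectral sequence, its pull-back to $\widetilde X^\circ$ comes from $P^\circ$. This pull-back is zero, because $\Sigma$ maps to a point of $X$. So on $\widetilde X$ the class $\alpha$ is a combination of the classes of the removed divisors, and it comes from $\PP^{n-1}$. Restricting to $\Sigma$ once more gives $\alpha=0$. Thus $H^2(X,\Q/\Z)\to H^2(Y,\Q/\Z)$ is injective, which is the dual of the assertion.

(ii) The first assertion follows from (i) and the global invariant cycle theorem. If $j:\ell\cap U\to\ell$ is the inclusion, then
\[
0\leqslant\dim H^1(\ell,j_*\V)=\sum_t\rank(T_t-1)-4n\leqslant2\deg\Delta-4n.
\]

(iii) This is as in \cite[Proposition 2.6]{FWZ}. By \S\ref{known}(b) and base change, $R^if_*\mathcal O_Y=\Omega^i_{\PP^n|\ell}$. Since $\Omega^1_{\PP^n|\ell}=\mathcal O(-2)\oplus\mathcal O(-1)^{n-1}$, we get $h^2(\mathcal O_Y)=1$. Finally $\sigma_{|Y}\neq0$ because $\dim Y>n$.
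\end{proof}

\begin{lemma}\label{vertical}
For every $t\in\ell$, the image of $H_2(X_t,\Z)$ in $H_2(X,\Z)$ lies in $\Ver$.
\end{lemma}

\begin{proof}
Since $L$ is primitive, Lemma \ref{lefschetz}(i) gives a class in $H_2(Y,\Z)$ of degree one over $\ell$. For a smooth fiber $X_\infty$, the Gysin sequence then shows that $H_1(Y\setminus X_\infty,\Z)=0$.

Join a base point $b$ to the critical values $t$ by disjoint paths in $\ell\setminus\{\infty\}$. Put $H=H_1(X_b,\Z)$. As $X_t$ is reduced, the specialization $H\to\pi_1(X_t)$ is surjective. Let $K_t$ be its kernel. By Mayer--Vietoris, $H/\sum K_t=H_1(Y\setminus X_\infty,\Z)=0$.

Consider Hopf's exact sequence
\[
\pi_2(X_t)\longrightarrow H_2(X_t,\Z)\longrightarrow{\textstyle\bigwedge^2}(H/K_t)\longrightarrow0.
\]
It shows that $K_t\wedge H\subset H_2(X_b,\Z)$ specializes to spherical classes. By Lemma \ref{singfiber}(i), these map into $\Ver$. The subgroups $K_t\wedge H$ generate $H_2(X_b,\Z)$, which settles the case of smooth fibers. The same sequence shows that $H_2(X_t,\Z)$ is generated by spherical classes and the image of $H_2(X_b,\Z)$.
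\end{proof}

\section{Sections that sweep out a divisor}

Let $G$ be the Grassmannian of lines in $\PP^n$, and take $\ell$ very general. The Hamiltonian flows make $f^{-1}(U)$ a torsor under an abelian scheme $A\to U$ with $\operatorname{Lie}A_b=T_b^*\PP^n$. By Lemma \ref{lefschetz}(ii) and the Lang--N\'eron theorem, the sections over $\ell$ form a countable set. So each of them spreads out to a family parametrized by a variety \'etale over $G$.

\subsection{}\label{normalfunction}
Let $\gamma\in H_2(X,\Z)$ be a Hodge class with $L\cdot\gamma=1$. By Lemma \ref{lefschetz}, it lifts to $H_2(Y,\Z)=H^{2n}(Y,\Z)$, and every lift $\tilde\gamma$ is a Hodge class. We attach a section to $\tilde\gamma$ by the usual construction of normal functions \cite{EZ}.

Lift $\tilde\gamma$ to a Deligne class $\xi\in H^{2n}_{\mathcal D}(Y,\Z(n))$. For $t\in\ell\cap U$, the cycle class identifies $X_t$ with the degree one part of $H^{2n}_{\mathcal D}(X_t,\Z(n))$. So the restrictions of $\xi$ define a holomorphic section $s_{\tilde\gamma}$ over $\ell\cap U$. The intermediate Jacobian $J^{2n-1}(Y)$ maps to zero in $\Alb(X_t)$ by Lemma \ref{lefschetz}(ii). Hence $s_{\tilde\gamma}$ does not depend on $\xi$.

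By the hard Lefschetz and Lefschetz $(1,1)$ theorems, some multiple $k\tilde\gamma$ is the class of a one-cycle $Z$. Then $k\,s_{\tilde\gamma}(t)$ is the Deligne class of $Z\cdot X_t$. So $s_{\tilde\gamma}$ is a branch of an algebraic finite \'etale cover of $\ell\cap U$. It is therefore algebraic and extends over $\ell$.

The normal function of $\xi-\operatorname{cl}(s_{\tilde\gamma})$ is zero, and so is its class in $H^1(\ell\cap U,R^{2n-1}f_*\Z)$. As $\ell\cap U$ is affine, this means that $\tilde\gamma-[s_{\tilde\gamma}]$ vanishes on $f^{-1}(\ell\cap U)$. Thus it comes from the second homology of the singular fibers. Lemma \ref{vertical} gives
\begin{equation}\label{congr}
[s_{\tilde\gamma}]\equiv\gamma\pmod{\Ver}\qquad\text{in }H_2(X,\Z).
\end{equation}

Put $K=\Ker(H_2(Y,\Z)\to H_2(X,\Z))$. The same construction gives a homomorphism $\kappa\mapsto y_\kappa$ from $K$ to the sections of $A$ over $\ell\cap U$, and
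\[
s_{\tilde\gamma+\kappa}=s_{\tilde\gamma}+y_\kappa.
\]
We spread out $s_{\tilde\gamma}$ and all $y_\kappa$ over a connected Galois \'etale cover $G'$ of an open subset $G^\circ\subset G$ consisting of lines that are general in the sense of \S3.

\subsection{}\label{quadric}
Let $s$ be a family of sections over $G'$, and $\sigma_s$ the $2$-form of \S\ref{full}. The tangent space of $G'$ at a point over $\ell$ is $H^0(\mathcal O_\ell(1))\otimes N$, where $N$ is the quotient of $\C^{n+1}$ by the plane corresponding to $\ell$.

If $z\in H^0(\mathcal O_\ell(1))$ vanishes at $b\in\ell\cap U$, then $z\otimes N$ is tangent to the lines through $b$. It is isotropic for $\sigma_s$, since $s(b)$ moves in the Lagrangian fiber $X_b$. Therefore
\[
\sigma_s(z\otimes v,z'\otimes v')=(z\wedge z')\,Q_s(v,v')
\]
for a symmetric form $Q_s$ on $N$. The family is full if and only if $Q_s$ is generically non-degenerate.

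Pairing with the other tangent vectors of the universal line at $(\ell,b)$, we find the following. Up to a non-zero factor, the derivative of $s(b)$ in the direction $z\otimes v$ is
\begin{equation}\label{derivative}
Q_s(v,\cdot)\in N^*\cong(T_b\PP^n/T_b\ell)^*\subset\operatorname{Lie}A_b.
\end{equation}
Compare \cite[Lemma 3.3 and Proposition 3.4]{FWZ}. If $y$ is a family of sections of $A$, it follows that
\[
Q_{s+y}=Q_s+Q_y,\qquad\sigma_{s+y}=\sigma_s+\sigma_y.
\]
Here $Q_y$ and the closed form $\sigma_y$ are additive in $y$ and independent of $s$, and \eqref{derivative} also holds for $y$.

\begin{lemma}\label{irreducible}
The variation $\V$ has no non-zero proper subvariation, and its underlying local system is isotypic.
\end{lemma}

\begin{proof}
A subvariation and its orthogonal complement would give two independent invariant classes in $H^2(X_b,\Q)$. This contradicts \S\ref{known}(b) and the global invariant cycle theorem. The local system is semisimple and its rational isotypic components are subvariations \cite[\S4.2]{De}, so there is only one.
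\end{proof}

The plane in the next lemma need not be general. For the use of the Radon transform on general planes, see \cite[Lemma 2.7]{FWZ}.

\begin{lemma}\label{radon}
Let $\Pi\subset\PP^n$ be a plane containing a line of $G^\circ$, and $\Pi^\vee$ the space of lines in $\Pi$. The local system on $\Pi^\vee\cap G^\circ$ with fibers $H^1(\ell,j_*\V)$ has a non-trivial simple constituent.
\end{lemma}

\begin{proof}
The fundamental group of $\Pi\cap U$ surjects onto that of $U$. So the restriction of $\V$ is a sum of copies of one non-trivial simple local system $\V_1$.

By Brylinski \cite[Th\'eor\`eme 5.5]{Br}, the Radon transform is an equivalence between the perverse sheaves on $\Pi$ and those on $\Pi^\vee$, both taken modulo constant sheaves. Its inverse is the dual transform. Let $\mathcal N$ be the simple perverse sheaf corresponding to the intersection complex of $\V_1$. The generic stalk of the transform is $H^1(\ell,j_*\V_1)$. If the lemma fails, then $\mathcal N$ does not have full support. It is not supported at a point, since the dual transform would then be supported on a line.

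So $\mathcal N$ is the intersection complex of a local system $\mathbb E$ on an irreducible curve $Z\subset\Pi^\vee$. On a dense open subset of $\Pi$, its dual transform is the local system
\[
b\longmapsto\bigoplus_{z\in Z\cap b^\vee}\mathbb E_z,
\]
where $b^\vee$ is the pencil of lines through $b$. Its only non-trivial constituent is $\V_1$.

Suppose $\deg Z\geqslant2$. A loop around a general point of the dual curve $Z^\vee\subset\Pi$ interchanges two summands, so it has the eigenvalue $-1$. Thus $Z^\vee\subset\Delta$. A line of $G^\circ$ in $\Pi$ meets $Z^\vee$ and is transversal to $\Delta$. This contradicts Lemma \ref{singfiber}(ii).

Hence $Z$ is the pencil of lines through a point, and $\V$ is constant along a general line $\lambda$ of this pencil. Let $Y_\lambda$ be a smooth projective model of the component of $f^{-1}(\lambda)$ dominating $\lambda$. We have $H^1(\lambda,j_*\V)=0$. By the decomposition theorem, a class in $H^2(Y_\lambda,\C)$ that vanishes on the general fiber is then a combination of components of fibers. This forces $\sigma$ to vanish on $Y_\lambda$, which is impossible as $\dim Y_\lambda>n$.
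\end{proof}

\begin{proposition}\label{nondegenerate}
There is $\kappa\in K$ such that $Q_\kappa:=Q_{y_\kappa}$ is generically non-degenerate.
\end{proposition}

\begin{proof}
Choose $\kappa$ with $Q_\kappa$ of maximal generic rank. By Zariski density this rank is also maximal over $K\otimes\C$. Suppose that $N_0=\Ker Q_\kappa$ has generic dimension $k>0$. We work on a small open subset of $G'$ where its dimension is $k$. By maximality, every $Q_\lambda$ with $\lambda\in K$ vanishes on $N_0\times N_0$.

Let $P(\ell)\cong\PP^{k+1}$ be the linear space spanned by $\ell$ and $N_0$. The kernel of the closed form $\sigma_{y_\kappa}$ is $H^0(\mathcal O_\ell(1))\otimes N_0$, and it defines a foliation of rank $2k$. We claim that $P(\ell)$ is constant on its leaves.

On the lines through $b$, the map $y_\kappa(b)$ to $A_b$ has constant rank. Its fibers are tangent to $z\otimes N_0$, where $z(b)=0$. The image of its differential is constant along a local fiber, and by \eqref{derivative} this image is the conormal space of $P(\ell)$ at $b$. So $P(\ell)$ has zero derivative along $z\otimes N_0$. These subspaces span the foliation as $b$ varies, which proves the claim. By dimension, each leaf is open in the space of lines of $P(\ell)$.

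Choose a plane $\Pi$ with $\ell\subset\Pi\subset P(\ell)$. Let $\Pi'\subset G'$ be the component of the inverse image of $\Pi^\vee$ through our point. At every point of $\Pi'$, each $Q_\lambda$ vanishes on the line of $N$ defined by $\Pi$, because it does so on an open subset.

For general $b\in\Pi$, the inverse image $C_b\subset\Pi'$ of $b^\vee$ is irreducible by Bertini's theorem. By \eqref{derivative}, the derivatives of all the maps $y_\lambda(b):C_b\to A_b$ lie in the conormal space of $\Pi$. So the differences of their values generate a proper abelian subvariety of $A_b$. As $b$ varies, these subvarieties give a subvariation of $\V$, since $\pi_1(\Pi\cap U)\to\pi_1(U)$ is surjective. By Lemma \ref{irreducible} it is zero. Thus each $y_\lambda(b)$ is constant on $C_b$. It follows that each $y_\lambda$ is invariant under the Galois group of $\Pi'$ over $\Pi^\vee\cap G^\circ$.

Consequently the monodromy of $\Pi^\vee\cap G^\circ$ is trivial on the image of $K\otimes\Q$ in $H^1(\ell,j_*\V)$. By the decomposition theorem, $H^1(\ell,j_*\V)$ is a quotient of the space of classes of degree zero in $H_2(Y,\Q)$. So its quotient by the image of $K\otimes\Q$ is a subquotient of the constant space $H_2(X,\Q)$. This contradicts Lemma \ref{radon}.
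\end{proof}

\begin{definition}\label{defprog}
A \emph{progression} is a sequence of sections $s_k=s_0+ky$ $(k\in\Z)$ over a very general line such that
\begin{enumerate}[(a)]
\item $Q_y$ is generically non-degenerate;
\item $s_0$ and $s_1$ meet the same connected component of the smooth locus of every fiber;
\item $[s_1]\equiv[s_0]\equiv[s_{-1}]$ modulo $\Ver$.
\end{enumerate}
Two prime divisors $D,D'$ dominating $\PP^n$ are \emph{independent} if $\sigma^{n-1}$ vanishes on every component of $D\cap D'\cap f^{-1}(\Delta)$.
\end{definition}

A divisor ruled by sections over general lines is not independent of itself, because the points of its rulings over $\Delta$ sweep out subvarieties on which $\sigma^{n-1}\neq0$.

\begin{proposition}\label{existprog}
For every Hodge class $\gamma$ with $L\cdot\gamma=1$, there is a progression with $[s_0]\equiv\gamma$ modulo $\Ver$.
\end{proposition}

\begin{proof}
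Take $\kappa$ as in Proposition \ref{nondegenerate}. Among the sections $s_{\tilde\gamma+k\kappa}$, two meet the same components of the smooth loci of all singular fibers. Take them as $s_0$ and $s_1$, and use \eqref{congr}.
\end{proof}

\begin{lemma}\label{prog}
Let $(s_k)$ be a progression.
\begin{enumerate}[(i)]
\item For all but finitely many $k$, the family of $s_k$ is the family of rulings of a prime divisor $D_k$.
\item If $E$ is a prime divisor dominating $\PP^n$, then $D_k$ is independent of $E$ for all but finitely many $k$.
\item $[s_k]\equiv[s_0]$ modulo $\Ver$ for all $k$. There is $\upsilon\in\Ver$ with $\deg\upsilon>0$ such that
\[
[s_k]+[s_{-k}]=2[s_0]+k^2\upsilon\qquad(k\in\Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The polynomial $\det(Q_{s_0}+kQ_y)$ in $k$ is non-zero.

(ii) Let $Z$ be one of the finitely many components of $E\cap F_j$, with $\sigma^{n-1}\neq0$ on $Z$. Suppose $Z\subset D_k$. As in Lemma \ref{attach}, a general point $x\in Z$ lies on a general ruling $s$ of $D_k$. This ruling meets $F_j$ with multiplicity one at $x$, so $F_j$ is smooth there.

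The symplectic orthogonal $(T_xZ)^\perp$ is a plane. It contains $T_xs$ and the line $(T_xF_j)^\perp$, which is killed by $df$. Hence $df((T_xZ)^\perp)$ is the tangent direction of the line $f(s)$. So the generically finite map $Z\dashrightarrow G$, $x\mapsto f(s)$, depends only on $Z$ and not on $k$. Under this map, $\sigma_{s_0}+k\sigma_y$ is one of the finitely many branches of $\sigma_{|Z}$. As $\sigma_y\neq0$, this happens for finitely many $k$ only.

(iii) The Hamiltonian flows give an action of $T_t^*\PP^n$ on each fiber $X_t$. Its orbits in the smooth locus are open, so they are the connected components of that locus. By (b), $y$ is therefore the time one flow of a holomorphic section of $T^*\PP^n_{|\ell}$ near every point of $\ell$. So translation by $y$ is an automorphism $\tau$ of $Y$, and it acts trivially on the sheaves $R^if_*\Z$ on $\ell$.

The Leray filtration has three steps, so $(\tau-1)^3=0$ on $H^{2n}(Y,\Z)$. Together with (c), this gives the congruences. It also gives $\tau^k+\tau^{-k}-2=k^2(\tau-1)^2$, which is the formula with $\upsilon=[s_1]+[s_{-1}]-2[s_0]$.

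If $\deg\upsilon\leqslant0$, the curves $s_k$ have bounded degree. They then sweep out finitely many divisors only, contrary to (ii).
\end{proof}

Proposition \ref{existprog} and Lemma \ref{prog} complete the proof of Theorem \ref{sections}.

\section{Strings of sections}

Theorem \ref{sections} controls the class of a section only modulo $\Ver$. The error cannot simply be corrected by adding vertical rulings, because a section has only $\deg\Delta$ points at which they can be attached. We call these points, which lie over $\Delta$, its \emph{slots}. A slot over $\Delta_j$ has \emph{type} $j$. We shall absorb most of the error with the quadratic term in Lemma \ref{prog}(iii).

\subsection{}\label{link}
Let $D$ and $D'$ be independent, with $D'$ ruled by sections over general lines. Suppose that a tree ends in a ruling of $F_j$, attached at a point $x\in D$. The points $x$ sweep out a subvariety on which $\sigma^{n-1}\neq0$, so $x\notin D'$. On the other hand $D'\cdot\rho_j>0$ by Lemma \ref{dual}. By Lemma \ref{attach}, we can therefore attach a ruling of $D'$ at another point of the vertical ruling.

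In particular, from a free slot of type $j$ on a ruling of $D$ we can pass through a vertical ruling to a ruling of $D'$, arriving at a slot of type $j$. We call the vertical ruling a \emph{link}. A \emph{string} is a tree consisting of a chain of sections joined by links, together with single vertical rulings, the \emph{leaves}, attached at other slots.

Fix a progression, and put
\begin{equation}\label{mzero}
c=|\Ver/2\upsilon\Z|,\qquad m_0=2c+32.
\end{equation}

\begin{proposition}\label{string}
Let $\mathcal E$ be a finite set of prime divisors ruled by sections over general lines. There is a constant $C$ with the following property. Let $E_1,\dots,E_p\in\mathcal E$ with $p\geqslant1$, let $m\geqslant2p+m_0$, and let $\nu\in\Ver$ with $\deg\nu\geqslant Cm$. Then there is a string of $m$ sections of class
\[
\rho_{E_1}+\dots+\rho_{E_p}+(m-p)[s_0]+\nu.
\]
The places $1,3,\dots,2p-1$ are occupied by rulings of $E_1,\dots,E_p$, and the other places by members of the progression. The string can be built by successive attachments to the first section, leaving any one prescribed slot of that section free.
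\end{proposition}

\begin{proof}
By Lemma \ref{prog}, we may choose $a$ such that $D_a$ is independent of all members of $\mathcal E$. We then choose $b$ such that $D_k$ is defined and independent of $D_a$ whenever $|k|\geqslant b$.

Put $D_a$ at all even places and $E_1,\dots,E_p$ at the first $p$ odd places. At the next sixteen odd places put $D_{\pm k_1},\dots,D_{\pm k_8}$, where the integers $k_i\geqslant b$ will be chosen below. At the remaining odd places put $D_b$. Consecutive divisors are independent, so their rulings can be linked as in \S\ref{link}.

List the types of the slots of a section as $j_1,j_2,\dots,j_e$, the prescribed slot being the last. Here $e=\deg\Delta\geqslant4$ by Lemma \ref{lefschetz}(ii). Use links of types $j_1,j_2$ alternately in the first half of the chain, and of types $j_3,j_4$ in the second half. The two links at a section correspond to different entries of the list, so they can be placed at different slots. Every entry is unused on at least $m/2-3\geqslant c$ sections other than the first. Hence, for every $j$, we may attach up to $c$ leaves of class $\rho_j$.

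By Lemma \ref{prog}(iii), the chain without leaves has class
\[
\sum\rho_{E_i}+(m-p)[s_0]+\nu_0+(k_1^2+\dots+k_8^2)\upsilon.
\]
Here $\nu_0\in\Ver$ does not depend on the $k_i$, and $|\deg\nu_0|\leqslant C'm$ for a constant $C'$. By \eqref{mzero} we can write
\[
\nu-\nu_0=\sum_jc_j\rho_j+2r\upsilon,\qquad0\leqslant c_j<c,\quad r\in\Z.
\]
The integer $r$ is as large as we wish if $C$ is large. Put $w=\lfloor\sqrt r/2\rfloor$, and write $r-4w^2=x_1^2+\dots+x_4^2$ by Lagrange's theorem. Then $x_i^2\leqslant8w+3$. So the eight integers $w\pm x_i$ are at least $b$ for large $r$, and the sum of their squares is $2r$. Take them as $k_1,\dots,k_8$, and attach $c_j$ leaves of each type $j$.
\end{proof}

\section{Classes of large square}

We fix $\mathcal T$ and $\Gamma$ as in \S\ref{known}(c). The group $H_2(X,\Z)$ is the same for all $X\in\mathcal T$, and $\Gamma$ acts on it. Call $\beta$ \emph{good} if $q(\beta)>0$ and $\beta$ is the class of a ruling on a general member of $\mathcal T_{\beta^\sharp}$. This property is $\Gamma$-invariant. We say that $\beta$ \emph{lies over} $h\in\Lambda$ if $\beta^\sharp\in\Q_{>0}h$.

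\begin{theorem}\label{good}
Let $h\in\Lambda$ be primitive with $q(h)>0$.
\begin{enumerate}[(i)]
\item If $q(h)$ exceeds a constant depending only on $\mathcal T$, all classes over $h$ are good.
\item For every $h$, all but finitely many classes over $h$ are good.
\end{enumerate}
\end{theorem}

We need three lemmas.

\begin{lemma}\label{arithmetic}
There is a constant $b_0$ with the following property. For every primitive $h\in\Lambda$ with $q(h)>0$ and every $r>0$, there is a primitive isotropic $L\in\Lambda$ with $r<q(h,L)\leqslant r+b_0$.
\end{lemma}

\begin{proof}
Let $p$ be a prime dividing $2\delta$. As $\rank\Lambda\geqslant5$, we can fix finitely many primitive isotropic vectors that span a sublattice of finite index in $\Lambda\otimes\Z_p$. For one of them, the valuation $e_p$ of its product with $h$ is bounded independently of $h$. The integers $m$ with $v_p(m)=e_p$ for all $p\mid2\delta$ have uniformly bounded gaps. Fix a positive one.

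For every prime $p$, the equations $q(L)=0$ and $q(h,L)=m$ have a primitive solution $L_p$ over $\Z_p$. For $p\mid2\delta$, rescale the vector above by a unit. For the other primes, the form is non-degenerate of rank at least five modulo $p$. So there is a solution modulo $p$ that is linearly independent of $h$, and it lifts by Hensel's lemma.

Put $d=q(h)$. The vectors $dL_p-mh$ represent $-m^2d$ in $(h^\perp\cap\Lambda)\otimes\Z_p$. The lattice $h^\perp\cap\Lambda$ is indefinite of rank at least four. For such a lattice, local representations of a non-zero integer at all primes can be approximated, at any finite set of primes, by a global representation \cite[Chap.~9, Theorem 1.5]{Ca}. Let $x$ be a sufficiently close approximation at the primes dividing $md$. Then $L=(x+mh)/d$ is integral, primitive and isotropic, and $q(h,L)=m$.
\end{proof}

\begin{lemma}\label{deform}
Let $P\subset\Lambda_\Q$ be a hyperbolic plane containing a primitive isotropic vector $L$.
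\begin{enumerate}[(i)]
\item There is $X_1\in\mathcal T$ with $\NS(X_1)_\Q=P$ on which $L$ is nef.
\item For any such $X_1$, all points of $\Def(X_1,P)$ near $X_1$ are projective, and $L$ defines on them a Lagrangian fibration satisfying $(*)$.
\item Let $\Sigma$ be a coset of a lattice of full rank in $P^\perp$. Every neighborhood of $X_1$ in $\Def(X_1,P)$ contains a point at which some non-zero element of $\Sigma$ is of type $(1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $P^\perp$ has signature $(2,b_2-4)$ and dimension at least three.

(i) Take a very general period in $P^\perp$. After replacing it by its conjugate if necessary, $L$ is in the closure of the positive cone. As $P$ is isotropic of rank two, it contains finitely many wall classes. Choose the chamber whose closure contains $L$.

(ii) The fibration exists by \S\ref{known}(a) and (b). A divisor violating $(*)$ gives a wall class of type $(1,1)$ in $L^\perp=\Q L\oplus P^\perp$. Its component in $P^\perp$ is of type $(1,1)$, with bounded denominator and bounded negative square. The hypersurfaces that such vectors define in the period domain of $P^\perp$ are locally finite, and none of them contains $X_1$.

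(iii) Choose a non-zero real class in $P^\perp\otimes\mathbb R$ of type $(1,1)$ on $X_1$. It defines a smooth hypersurface of $\Def(X_1,P)$ through $X_1$. Approximate its direction by elements of $\Sigma$.
\end{proof}

\begin{lemma}\label{manypoints}
Let $f,g:X\to\PP^n$ be Lagrangian fibrations satisfying $(*)$, given by non-proportional classes $L$ and $M$. Let $\Delta_g$ be the discriminant of $g$. The normalization of a general $f$-vertical ruling of class $\rho_j$ has at least $M\cdot\rho_j+2$ distinct points over $\Delta_g$.
\end{lemma}

\begin{proof}
The form $\sigma^{n-1}$ vanishes on the inverse image of the singular locus of $\Delta_g$, because this set has dimension at most $2n-2$ and is a union of Lagrangian fibers. So a general ruling of $F_j$ avoids it.

As $q(F_j,M)>0$, the divisor $F_j$ dominates the base of $g$. Restricting to a general $(n-1)$-dimensional family of its rulings, we get a $\PP^1$-bundle $\mathcal C\to S$ with a generically finite map $\psi:\mathcal C\to\PP^n$. After shrinking $S$, the reduced inverse image $R$ of $\Delta_g$ is \'etale over $S$, say of degree $r$. The map
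\[
\psi^*\Omega^n_{\PP^n}(\log\Delta_g)\longrightarrow\Omega^n_{\mathcal C}(\log R)
\]
is injective. Taking degrees on a general fiber gives $r-2\geqslant(M\cdot\rho_j)(\deg\Delta_g-n-1)$. Finally $\deg\Delta_g\geqslant2n\geqslant n+2$.
\end{proof}

Once a plane $P$ is chosen, we write $e(\beta)$ for the component of $\beta^\sharp$ in $P^\perp$.

\begin{proof}[Proof of Theorem \ref{good}(i)]
The group $\Gamma$ has finitely many orbits of primitive isotropic vectors. For each representative $L$, choose $\gamma\in H_2(X,\Z)$ with $L\cdot\gamma=1$, and put $P=\Q L+\Q\gamma^\sharp$. Take $X_1$ as in Lemma \ref{deform}(i), very general in its deformation space $\Def(X_1,P)$. By Proposition \ref{existprog}, fix a progression on $X_1$ with $[s_0]\equiv\gamma$ modulo $\Ver$. Note that $e([s_k])=0$ for all $k$.

Since $X_1$ is very general, the divisors $F_j$, their rulings, and the families $s_{-1},s_0,s_1$ spread out over a neighborhood of $X_1$ in $\Def(X_1,P)$. They keep their classes and the properties in Definition \ref{defprog}. So the integer $m_0$ of \eqref{mzero} is constant on this neighborhood. Let $m_*$ be the maximum of these integers over the representatives $L$.

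Now let $h$ be given, and let $\beta_0$ be a class over $h$ that is primitive modulo torsion. Then $\beta_0^\sharp=h/a$ with $1\leqslant a\leqslant\delta$. By Lemma \ref{arithmetic}, there is a primitive isotropic $L$ such that $m=L\cdot\beta_0$ satisfies
\[
m_*+2<m\leqslant\delta(m_*+2)+b_0.
\]
Acting by $\Gamma$, we may assume that $L$ is one of the representatives.

For $u$ in a suitable lattice $T_0$ of full rank in $P^\perp$, the Eichler transvection
\[
x\longmapsto x+q(x,L)u-\bigl(q(x,u)+\tfrac12q(x,L)q(u)\bigr)L
\]
comes from $\Gamma$. It fixes $L$ and adds $mu$ to $e(\beta_0)$. The vector $e(\beta_0)$ lies in a fixed lattice. So only finitely many triples $(L,m,\Sigma)$ occur, where $\Sigma=e(\beta_0)+mT_0$.

For each triple, use Lemma \ref{deform} to choose, once and for all, a point $X$ of the neighborhood above satisfying $(*)$ and a non-zero $e\in\Sigma$ of type $(1,1)$ on $X$. After a transvection we have $e(\beta_0)=e$. Then $\beta_0$ is a Hodge class on $X$. It suffices to find a bound for each of these finitely many choices.

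The classes $\beta'$ with $L\cdot\beta'=m$ and $e(\beta')=e$ form finitely many cosets of $\Ver$. For each coset, Theorem \ref{sections} gives a divisor $E$ with $\rho_E\equiv\beta'-(m-1)[s_0]$ modulo $\Ver$. Let $\mathcal E$ be the set of these divisors and $C$ the constant of Proposition \ref{string}.

Any class $\beta$ over $h$ is a sum $\beta_1+\dots+\beta_k$ of classes congruent to $\beta_0$ modulo torsion. Write
\[
\beta_i=\rho_{E_i}+(m-1)[s_0]+\nu_i,\qquad E_i\in\mathcal E,\quad\nu_i\in\Ver.
\]
The difference $q(\beta_0)-2m\deg\nu_i$ is bounded. So if $q(h)$ is large enough, then $\deg\nu_i\geqslant Cm$ for all $i$. Also $km\geqslant2k+m_0$. By Proposition \ref{string}, $\beta$ is the class of a string of $km$ sections in which the rulings of $E_1,\dots,E_k$ occupy the places $1,3,\dots,2k-1$.

It remains to check the hypothesis of Proposition \ref{smoothing}. A leaf has a non-zero isotropic class, so it is not proportional to $\beta$. Any other node cuts off an initial part containing $r$ sections, with $1\leqslant r<km$. The class $\beta'$ of this part satisfies
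\[
L\cdot\beta'=r,\qquad e(\beta')=\min(k,\lceil r/2\rceil)\,e.
\]
Proportionality to $\beta$ would give $e(\beta')=(r/m)e$. This is impossible, since $r/m<k$ and $r/m<r/2$. Hence $\beta$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{good}(ii)]
When $q(h)$ is small, sections and $f$-vertical rulings may not suffice. We use the vertical rulings of a second fibration as well.

\emph{Step 1: choice of the fibrations.} Put $d=q(h)$. Choose a primitive isotropic $L$ with $l=q(h,L)$ large, and put $P=\Q h+\Q L$.

We claim that $d(P\cap\Lambda)\subset\Z h+\Z L$. Suppose $(ah+bL)/r\in\Lambda$ with $\gcd(a,b,r)=1$. As $L$ is primitive, $a$ is prime to $r$. Pairing with $L$ gives $r\mid l$, and pairing with $h$ then gives $r\mid d$.

So for a wall class $z\in P$ we have $dz=ah+bL$ with non-zero integers $a,b$, and $d^2q(z)=a(ad+2bl)$. This number is non-zero and bounded. Hence $a$, and then $l$, are bounded. Thus $P$ contains no wall class if $l$ is large.

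The other primitive isotropic class of $P$ that is positive on $h$ is
\[
M=(2lh-dL)/d'
\]
for a positive integer $d'$. The claim gives $d'\mid d^2$. We have $q(L,M)=2l^2/d'$ and $q(h,M)=ld/d'$. Taking $l$ large, we may assume
\begin{equation}\label{slope}
\varepsilon:=\frac{\delta}{q(L,M)}<\frac d{d'}=\frac{q(h,M)}{q(h,L)}.
\end{equation}

Take $X_1$ as in Lemma \ref{deform}(i). Both $L$ and $M$ are nef on it, since there are no walls. By Lemma \ref{deform}(ii) and (iii), there is a nearby $X\in\Def(X_1,P)$ with two properties. The classes $L,M$ define fibrations $f,g$ satisfying $(*)$. Moreover, there is a Hodge class $\gamma$ with $L\cdot\gamma=1$ and $e:=e(\gamma)\neq0$. Fix a progression for $f$ with $[s_0]\equiv\gamma$ modulo $\Ver$, and let $m_0$ be as in \eqref{mzero}. The group $\Ver$ always refers to $f$.

\emph{Step 2: a long vertical tree.} Start with a ruling of a fixed $D_k$, and attach an $f$-vertical ruling $C_1$ at one of its slots. Suppose that the $f$-vertical ruling $C_i$ has just been attached. By Lemma \ref{manypoints}, it has at least $M\cdot C_i+1$ free points over $\Delta_g$. Attach $g$-vertical rulings at $M\cdot C_i+1$ of them. By the same lemma with $f$ and $g$ interchanged, one of these rulings has a free point over $\Delta$. Attach an $f$-vertical ruling $C_{i+1}$ there, and keep the other $g$-vertical rulings as leaves.

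Let $\theta_r$ be the class of the tree ending in $C_r$. Each $g$-vertical ruling has $L$-degree at least $q(L,M)/\delta=1/\varepsilon$. So each step increases the $L$-degree by at least $(M\cdot C_i)/\varepsilon$. The increase is also bounded, since there are finitely many vertical classes. Therefore
\[
M\cdot\theta_r\leqslant\varepsilon\,(L\cdot\theta_r)+O(1).
\]

\emph{Step 3: completion by a string.} Let $\beta$ lie over $h$, with $L\cdot\beta$ large. Choose $r$ such that $m=L\cdot(\beta-\theta_r)$ is at least $m_0+2$ and is bounded independently of $\beta$. The Hodge class $\beta-\theta_r-(m-1)[s_0]$ has $L$-degree one, and its component in $P^\perp$ is $-me$. So it belongs to one of finitely many cosets of $\Ver$.

For each coset, choose a divisor $E$ ruled by sections with $\rho_E$ in that coset. By Proposition \ref{existprog} and Lemma \ref{prog}, we can choose $E$ independent of every component of $g^{-1}(\Delta_g)$. Then
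\[
\beta=\theta_r+\rho_E+(m-1)[s_0]+\nu,\qquad\nu\in\Ver,
\]
and
\[
M\cdot\nu\geqslant\Bigl(\frac d{d'}-\varepsilon\Bigr)(L\cdot\beta)-O(1).
\]
By \eqref{slope}, $\deg\nu$ tends to infinity with $L\cdot\beta$. We attach a ruling of $E$ to $C_r$ as in \S\ref{link}. We then continue by Proposition \ref{string} with $p=1$. The result is a tree of class $\beta$.

The tree contains one ruling of $E$ and $m$ other sections. Each of the latter has component $e$ in $P^\perp$, while the vertical rulings have component zero. Cut the tree at any node, and consider the part that does not contain the ruling of $E$. If this part is a single leaf, its class is non-zero and isotropic. Otherwise it contains a section, so its component in $P^\perp$ is a positive multiple of $e$. In neither case is its class proportional to $\beta$. By Proposition \ref{smoothing}, $\beta$ is good.
\end{proof}

\begin{proof}[Proof of Main Theorem]
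The primitive vectors of $\Lambda$ of bounded positive square form finitely many $\Gamma$-orbits. By Theorem \ref{good}, the classes of positive square that are not good therefore form finitely many $\Gamma$-orbits, so their squares are bounded. There are finitely many deformation types in dimension $2n$ by \S\ref{known}(a). This proves (i).

For (ii), put $(X,\beta)$ in a locally complete polarized family. The relative space of stable maps of class $\beta$ is proper over the base, so the union of their images is closed. By (i), this union contains a divisor in the general fiber. By semicontinuity of the fiber dimension, it contains a divisor in $X$. Thus some component of $\overline M_0(X,\beta)$ is full. By \S\ref{full}, the image cycle of its general member is a connected effective sum of rulings.
\end{proof}

\end{document}
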